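\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\G{\Gamma}
\def\e{\epsilon}
\def\la{\lambda}
\def\om{\omega}
\def\Id{\mathrm{Id}}
\def\Diff{\mathrm{Diff}}
\def\Prob{\mathrm{Prob}}
\def\dist{\mathrm{dist}}
\def\pr{\mathrm{pr}}

\begin{document}

\title[Groups of diffeomorphisms of bounded exponent]
{Amenability for groups of diffeomorphisms of bounded exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finitely generated groups of bounded exponent that act faithfully by
$C^{1+\theta}$ diffeomorphisms on a closed connected manifold of arbitrary
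dimension. We prove that every such action is topologically amenable, so that the
group is amenable once it preserves a probability measure. The main step is an
approximation of the top Lyapunov exponent of a reversible random composition of
diffeomorphisms by norms of derivatives along periodic words. This step allows
zero exponents. As a corollary, the free Burnside groups of large odd exponent
have no faithful volume preserving $C^{1+\theta}$ action on any closed connected
manifold, and the measure preserving Burnside problem has a positive answer for
Kazhdan groups of bounded exponent.
\end{abstract}

\maketitle

\section{Introduction and statements of the results}

A group has {\em bounded exponent}\, if for some $N\ge1$ all its elements satisfy
$g^N=e$. The largest such group on $k$ generators is the free Burnside group
$B(k,N)$. Novikov and Adian proved that it is infinite for $k\ge2$ and large odd
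$N$ \cite{NA}. On the other hand, by a theorem of Burnside, groups of real matrices
of bounded exponent are finite.

Ghys and Farb asked whether a finitely generated torsion group acting faithfully
on a compact manifold must be finite, see \cite{F,HKR}. This is known as the
Burnside problem for transformation groups. Most of the results concern surfaces.
Guelman and Liousse treated surfaces of higher genus and measure preserving
actions on the torus \cite{GL14,GL17}. Hurtado, Kocsard, and Rodr\'iguez Hertz
treated groups of bounded exponent of area preserving $C^\infty$ diffeomorphisms
of $S^2$ \cite{HKR}. In higher dimensions the results we know of, such as
\cite{RS}, rely on special topology of the manifold. To our knowledge it has not
been decided whether the groups $B(k,N)$ themselves can act faithfully by volume
preserving diffeomorphisms, even on $S^3$. We answer this question for large odd
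$N$ in all dimensions.

Throughout the paper $M$ is a closed connected smooth manifold, $0<\theta\le1$, and
$\Diff^{1+\theta}(M)$ is the group of $C^1$ diffeomorphisms with $\theta$-H\"older
derivative. For a countable group $\G$ we denote by $\Prob(\G)\subset \ell^1(\G)$ the
set of probability measures on $\G$. The group acts on it by left translations.

\begin{definition}\label{amenable}
An action of $\G$ on $M$ is {\em topologically amenable} if for each finite set
$F\subset\G$ and each $\e>0$ there is a continuous map $x\mapsto p_x$ from $M$ to
$\Prob(\G)$ such that
$$
\|\,p_{gx}-g\,p_x\|_1<\e \quad\text{for all } x\in M \text{ and } g\in F.
$$
\end{definition}

Our main result makes no assumption on the dimension or the topology of $M$.

\begin{theorem}\label{main}
Let $\G$ be a finitely generated subgroup of $\,\Diff^{1+\theta}(M)$ of bounded
exponent. Then the action of $\G$ on $M$ is topologically amenable.

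If, in addition, $\G$ preserves a Borel probability measure on $M$, then the group
$\G$ is amenable. Moreover, in this case the entropy $H(\nu^{*n})$ is $o(n)$ for
every finitely supported symmetric probability measure $\nu$ on $\G$.
\end{theorem}

\begin{corollary}\label{burnside} $\,$

\noindent{\bf (i)} For $k\ge2$ and odd $N\ge665$, the group $B(k,N)$ has no faithful
action on $M$ by $C^{1+\theta}$ diffeomorphisms preserving a Borel probability measure.
In particular, it has no faithful volume preserving or symplectic $C^{1+\theta}$ action.

\noindent{\bf (ii)} Every action of a group of bounded exponent with Kazhdan's
property (T) on $M$ by $C^{1+\theta}$ diffeomorphisms preserving a Borel probability
measure factors through a finite group.
\end{corollary}

Infinite groups as in (ii) arise as quotients of torsion free hyperbolic groups
with property (T) \cite{O}. We do not prove that $\G$ in Theorem \ref{main} is always
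finite. For measure preserving actions, the theorem reduces finiteness to a question
about abstract groups: is every finitely generated amenable group of bounded exponent
finite? As far as we know, that question is open. Without an invariant measure,
we do not exclude topologically amenable actions of $B(k,N)$.

\vskip.1cm

The proof is based on Lyapunov exponents of random compositions. To cover actions
with no invariant measure, we let the diffeomorphism applied at each step depend on
the current state.

\begin{definition}\label{walk}
Let $\G$ be a subgroup of $\,\Diff^{1+\theta}(M)$. A {\em reversible walk} with values
in $\G$ consists of a finite set $S$ with an involution $s\mapsto \bar s$,
a probability vector $\nu$ on $S$ with $\nu(\bar s)=\nu(s)>0$, a standard probability
space $(Y,m)$, a measurable map $\pi:Y\to M$, invertible measure preserving maps
$\tau_s:Y\to Y$, and a measurable map $c:S\times Y\to\G$ with finitely many values,
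such that
$$
\tau_{\bar s}=\tau_s^{-1},\qquad c(\bar s,\tau_sy)=c(s,y)^{-1},\qquad
\pi(\tau_sy)=c(s,y)\,\pi(y).
$$
The walk is {\em ergodic} if every set invariant under all $\tau_s$ has measure $0$ or $1$.
\end{definition}

The basic example is a symmetric random walk on a group that preserves a measure $m$
on $M$. In this case $Y=M$, $S\subset\G$, and $\tau_s=c(s,y)=s$.

A {\em trajectory}\, is a point $Z=(y_0,(\om_t)_{t\in\Z})$ of the space $Y\times S^\Z$,
which we equip with the measure $\PP=m\times\nu^\Z$. It determines the sequences
$$
y_{t+1}=\tau_{\om_t}y_t,\qquad x_t=\pi(y_t),\qquad g_t=c(\om_t,y_t),\qquad
G_n=g_{n-1}\cdots g_0 .
$$
The {\em top exponent}\, of an ergodic walk is the almost sure limit
$$
\la=\lim_{n\to\infty}\frac1n\log\|D_{x_0}G_n\|.
$$

\begin{theorem}\label{approx}
Consider an ergodic reversible walk with values in $\G$ and with top exponent $\la>0$.
For each $\e>0$ and $q_0\ge2$ there exist arbitrarily large $n$ and elements
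$f_1,f_2,f_3\in\G$, each a product of $n$ values of $c$, with the following property.
For every even $q$ with $2\le q\le q_0$ and every
\begin{equation}\label{word}
w=f_{i_q}^{-1}f_{i_{q-1}}\cdots f_{i_2}^{-1}f_{i_1},\quad\text{where } i_j\ne i_{j+1}
\text{ for all } j,
\end{equation}
there is a point $z\in M$ such that
$$
\left|\,\la-\frac1{qn}\log\|D_zw\|\,\right|<\e.
$$
\end{theorem}

In particular, this applies to the periodic words $w=(f_2^{-1}f_1)^N$ with $2N\le q_0$.
Recall that a group {\em satisfies a law}\, if some nontrivial element of a free group
is mapped to $e$ by every homomorphism into the group.

\begin{corollary}\label{law}
If a subgroup of $\,\Diff^{1+\theta}(M)$ satisfies a law, then all Lyapunov exponents
of every ergodic reversible walk with values in it are zero.
\end{corollary}

In \cite{HKR} nonzero exponents are excluded by a closing lemma in the spirit of
Katok \cite{Ka}. For area preserving maps of a surface, one nonzero exponent makes
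the measure hyperbolic, and closing gives a hyperbolic periodic point. In higher
dimensions some exponents may vanish, and this argument is not available.
We use instead the main idea of Kalinin and Sadovskaya \cite{KS}. They showed that
the top exponent of a Banach cocycle is approximated by the {\em norms}\, of
products along closed orbit segments, although it need not be approximated by their
spectral radii. The reason is that nearly sharp bounds for all partial products make
the norm stable under exponentially small errors. A large norm is all we need to
contradict $w^N=\Id$, so we never look for a periodic point in $M$.

The closing is supplied in \cite{KS} by hyperbolicity of the base. Here we need
returns in $M$ that are exponentially precise in their length, also in the directions
with zero exponents. Such returns are not needed for $N=1$, a case related to
the Liv\v{s}ic theorem of Avila, Kocsard, and Liu \cite{AKL}. We obtain them from
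reversibility and an entropy increment argument of the kind used for random walks
in \cite{KV}. Finally, when all exponents vanish, we count group elements using
the rigidity of diffeomorphisms of finite order.

\begin{remark}
Hou, Izeki, Ji, Karlsson, and Wu \cite{HIJKW} recently proved that random walks on
groups of bounded exponent have zero drift in isometric actions on CAT(0) spaces.
Applied to the space of measurable Riemannian metrics, their result gives another
route to Corollary \ref{law} for the law $g^N=e$ and the basic example above. The walks
that we use for the first statement of Theorem \ref{main} are not of this form.
\end{remark}

Section 2 contains preliminaries on exponents of reversible walks, and Section 3 the
construction of returns. We prove Theorem \ref{approx} in Section 4 and deduce
the other statements in Section 5.


\section{Reversible walks and their exponents}

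We embed $M$ smoothly in some $\R^d$ and use the induced Riemannian metric. Let
$P_x$ be the orthogonal projection of $\R^d$ onto $T_xM$, and let $\pr$ be the nearest
point retraction of a tubular neighborhood onto $M$. For a diffeomorphism $g$ we set
$\hat g=g\circ\pr$ and
$$
A(g,x)=D_x\hat g=D_xg\circ P_x,\qquad x\in M.
$$
This is a $d\times d$ matrix of norm $\|D_xg\|$, and $A(hg,x)=A(h,gx)A(g,x)$.

Given a finite symmetric subset of $\Diff^{1+\theta}(M)$, such as the set of values
of $c$, there are $L\ge1$ and $r_0>0$ such that for all $g$ in this set,
$x,z\in M$, and $v\in\R^d$ with $|v|\le r_0$
\begin{equation}\label{holder}
\begin{aligned}
&\|A(g,x)-A(g,z)\|\le L\,|x-z|^\theta,\\
&|\,\hat g(x+v)-gx-A(g,x)v\,|\le L\,|v|^{1+\theta}.
\end{aligned}
\end{equation}
For any sequence of matrices $B_t$ we write $B_{a,b}=B_{b-1}\cdots B_a$ if $a<b$, and
$B_{a,a}=\Id$. Along a trajectory we use this notation for $A_t=A(g_t,x_t)$.

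\vskip.1cm

Let us fix an ergodic reversible walk. The time shift on trajectories preserves $\PP$,
and it is ergodic by Kakutani's random ergodic theorem \cite{Kak}. The measure $\PP$ is
also preserved by the time reversal $Z\mapsto\check Z$, where
$\check y_0=y_0$ and $\check\om_t=\overline{\om_{-1-t}}$. When $n$ is fixed, we write
$Z^*$ for the reversal of the $n$-th shift of $Z$. By Definition \ref{walk},
\begin{equation}\label{star}
y_t^*=y_{n-t},\qquad g_t^*=g_{n-1-t}^{-1},\qquad G_n(Z^*)=G_n(Z)^{-1}.
\end{equation}
The map $Z\mapsto Z^*$ is a measure preserving involution, and the $n$-th shift of
$Z^*$ is $\check Z$.

Let $\la=\la_1>\dots>\la_l$ be the Lyapunov exponents of the cocycle $D_{x_0}G_n$ and let
$T_{x_t}M=\bigoplus_i E^i_t$ be its Oseledets splitting, see \cite{BP}. By \eqref{star},
$\|D_{x_0}G_n\|$ and $\|(D_{x_0}G_n)^{-1}\|$ have the same distribution, and hence
\begin{equation}\label{symm}
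\la_l=-\la.
\end{equation}

For the rest of this section, and in Sections 3 and 4, we assume that $\la>0$.
Then $l\ge2$, and we fix $\kappa>0$ smaller than $\la_1-\la_2$ and than all positive
exponents. We use two splittings $\R^d=U^\iota_t\oplus V^\iota_t$, $\iota=0,1$:
$$
\begin{aligned}
&U^0_t=\bigoplus_{\la_i>0}E^i_t, &\qquad &V^0_t=(T_{x_t}M)^\perp\oplus\bigoplus_{\la_i\le0}E^i_t,\\
&U^1_t=E^1_t, &\qquad &V^1_t=(T_{x_t}M)^\perp\oplus\bigoplus_{i\ge2}E^i_t .
\end{aligned}
$$
The matrix $A_t$ maps $U^\iota_t$ isomorphically onto $U^\iota_{t+1}$ and maps
$V^\iota_t$ into $V^\iota_{t+1}$. The space $V^\iota_0$ is determined by forward growth
rates, so it is a function of $(y_0,\om_0,\om_1,\dots)$. Similarly, $U^\iota_0$ is a function
of $(y_0,\om_{-1},\om_{-2},\dots)$.

We call a trajectory {\em $(n,\e)$-regular}\, if the following holds with $K=e^{\e n}$
for all $0\le a\le b\le n$. The projections defined by the two splittings
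$U^\iota_a\oplus V^\iota_a$ have norms at most $K$, and
\begin{align}
&\|A_{a,b}\|\le Ke^{\la(b-a)},\label{R1}\\
&\|A_{a,b}|_{V^0_a}\|\le K,\qquad\qquad\;\; \|(A_{a,b}|_{U^0_a})^{-1}\|\le Ke^{-\kappa(b-a)},\label{R2}\\
&\|A_{0,n}|_{V^1_0}\|\le Ke^{(\la-\kappa)n},\quad \|(A_{0,n}|_{U^1_0})^{-1}\|\le Ke^{-\la n}.\label{R3}
\end{align}

\begin{lemma}\label{regular}
For each $\e>0$, the probability that $Z$ is $(n,\e)$-regular tends to $1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
By the Oseledets theorem, for almost every $Z$ there is $C=C(Z)$ such that for all
$t\ge0$ and all unit vectors $v\in E^i_0$
$$
C^{-1}e^{(\la_i-\e/4)t}\le|A_{0,t}v|\le Ce^{(\la_i+\e/4)t},
$$
and the projections onto the spaces $E^i_t$ have norms at most $Ce^{\e t/4}$.
Hence for $0\le a\le b\le n$ the matrix $A_{a,b}$ multiplies lengths of vectors
in $E^i_a$ by $e^{\la_i(b-a)}$, up to a factor of at most $C^2e^{\e n/2}$.
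Decomposing vectors along the $E^i_a$, we see that $Z$ is $(n,\e)$-regular for all large $n$.
\end{proof}


\section{Exponentially precise returns}

In this section we find trajectories of length $n$ whose initial points are
exponentially close, and so are their final points. Going forward along one of them
and backward along another gives a loop. We must also make sure that the second half of
the loop does not undo the growth of the first half.

For a fixed $n$, we say that $Z'$ {\em continues}\, $Z$ with constants $(K_0,r)$ if
$$
|x_n(Z)-x_0(Z')|\le r\quad\text{and}\quad U^\iota_n(Z)\oplus V^\iota_0(Z')=\R^d
\;\text{ for }\iota=0,1,
$$
and the projections defined by these two splittings have norms less than $K_0$.

\begin{proposition}\label{returns}
There exist $K_0\ge1$ and $\gamma>0$, depending only on the walk, with the following
property. For each $\e>0$ there are arbitrarily large $n$ and trajectories
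$Z_1,Z_2,Z_3$ such that

\noindent{\bf (i)} all $Z_i$ and $Z_i^*$ are $(n,\e)$-regular,

\noindent{\bf (ii)} for $i\ne j$, the trajectory $Z_j$ continues $Z_i^*$, and $Z_j^*$
continues $Z_i$, with constants $(K_0,e^{-\gamma n})$.
\end{proposition}

It is essential that $\gamma$ does not depend on $\e$. In the proof, $H$ and $I$ denote
Shannon entropy and mutual information. We use Pinsker's inequality: the
$\ell^1$ distance between two distributions with relative entropy $h$ is at most $\sqrt{2h}$.

\begin{proof}
We set $\eta=1/100$. First we reduce transversality to a condition on finitely many
letters. Let
$$
\Phi(Z)=\big(U^0_0(\check Z),\,U^1_0(\check Z),\,V^0_0(Z),\,V^1_0(Z)\big).
$$
This is a measurable function of $(y_0,\om_0,\om_1,\dots)$ with values in a product
$\mathcal X$ of Grassmannians. Since $U^\iota_n(Z^*)=U^\iota_0(\check Z)$, the
conditions on the splittings in the statement ``$Z'$ continues $Z^*$\,'' say that
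$(\Phi(Z),\Phi(Z'))$ lies in an open set $\mathcal O(K_0)\subset\mathcal X^2$,
which does not depend on $n$. We use the maximum metric on $\mathcal X^2$.

Suppose for a moment that $Z$ and $Z'$ have the same initial state, distributed
according to $m$, and independent letters. The trajectory that uses the letters of
$\check Z$ at negative times and those of $Z'$ at nonnegative times has law $\PP$.
Therefore $U^\iota_0(\check Z)\oplus V^\iota_0(Z')=\R^d$ almost surely. So there are
$K_0$ and $\delta>0$ such that, with probability at least $1-\eta$, the closed
$2\delta$-ball around $(\Phi(Z),\Phi(Z'))$ lies in $\mathcal O(K_0)$.

Since $\Phi$ is measurable, there are a finite partition $\mathcal Q$ of $Y$, an integer
$\ell\ge1$, and a map $\phi:\mathcal Q\times S^\ell\to\mathcal X$ such that
\begin{equation}\label{phi}
\PP\big\{\dist\big(\Phi(Z),\,\phi(\mathcal Q(y_0),\alpha)\big)>\delta\big\}\le\eta,
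\quad\text{where }\alpha=(\om_0,\dots,\om_{\ell-1}).
\end{equation}
We call a triple $(Q,\alpha,\alpha')\in\mathcal Q\times S^\ell\times S^\ell$ {\em good}\, if
the closed $\delta$-ball around $(\phi(Q,\alpha),\phi(Q,\alpha'))$ lies in
$\mathcal O(K_0)$. By the previous paragraph and \eqref{phi},
\begin{equation}\label{good}
(m\times\nu^\ell\times\nu^\ell)\{\text{good triples}\}\ge1-3\eta .
\end{equation}

Next we choose $n$. For each integer $k\ge1$ we take a finite partition $\mathcal P$ of
$Y$ refining $\mathcal Q$ such that the images of its elements under $\pi$ have
diameters at most $e^{-k}$. We can do this with $\log\#\mathcal P\le Ck$, where $C$ does
not depend on $k$. Let
$$
H_t=H(\mathcal P(y_t)\,|\,y_0),\qquad\text{so that }\,0\le H_t\le Ck .
$$
We fix an integer $J\ge 2C/\eta^2$. The sum of the $Jk$ differences
$H_{j\ell}-H_{(j-1)\ell}$ over $Jk<j\le2Jk$ is at most $Ck$. Hence there is $n$ with
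\begin{equation}\label{plateau}
Jk\ell<n\le2Jk\ell\quad\text{and}\quad H_n-H_{n-\ell}\le\eta^2/2 .
\end{equation}
We set $\gamma=1/(2J\ell)$. Then $e^{-k}\le e^{-\gamma n}$, and $n\to\infty$ as $k\to\infty$.

Let $R=(\mathcal P(y_0),\mathcal P(y_n))$. The letters $\alpha$ are independent of $y_0$.
Given $y_0$ and $\alpha$, the state $y_n$ is obtained by $n-\ell$ independent steps
from $y_\ell$, and $y_\ell$ has law $m$. Therefore
$H(\mathcal P(y_n)\,|\,y_0,\alpha)=H_{n-\ell}$ and
\begin{equation}\label{info}
I(\alpha;R)\le I\big(\alpha;(y_0,\mathcal P(y_n))\big)=I(\alpha;\mathcal P(y_n)\,|\,y_0)
=H_n-H_{n-\ell}\le\eta^2/2 .
\end{equation}
By Pinsker's and Jensen's inequalities, the expected $\ell^1$ distance between $\nu^\ell$ and
the conditional law of $\alpha$ given $R$ is at most $\eta$.

Now we sample $R$, and then sample $Z_1,Z_2,Z_3$ independently from
$\PP(\,\cdot\,|\,R)$. Each $Z_i$ has law $\PP$. The three points $x_0(Z_i)$ are within
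$e^{-\gamma n}$ of each other, and so are the points $x_n(Z_i)$. For $i\ne j$, the law of
$(R,\alpha(Z_i),\alpha(Z_j))$ is at $\ell^1$ distance at most $2\eta$ from the
product of its three marginals. So the probabilities of any event under these two laws
differ by at most $\eta$. Since $R$ determines $\mathcal Q(y_0)$, \eqref{good} shows that
$(\mathcal Q(y_0),\alpha(Z_i),\alpha(Z_j))$ is good with probability at least $1-4\eta$.
Applying \eqref{phi} to $Z_i$ and $Z_j$, we conclude that $Z_j$ continues $Z_i^*$
with probability at least $1-6\eta$.

The involution $Z\mapsto Z^*$ preserves $\PP$ and interchanges the two coordinates of $R$.
Hence $(Z_1^*,Z_2^*,Z_3^*)$ has the same law as $(Z_1,Z_2,Z_3)$, and $Z_j^*$ continues
$Z_i$ with probability at least $1-6\eta$ as well. Part (ii) consists of twelve such
conditions, so it holds with probability at least $1-72\eta>1/4$.
By Lemma \ref{regular}, the probability of (i) tends to $1$ as $k\to\infty$.
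\end{proof}


\section{Proof of Theorem \ref{approx}}

\subsection{Preliminary results.}
The first lemma is a version, for uniformly small errors, of the comparison of
products in \cite[Section 4]{KS}.

\begin{lemma}\label{products}
Let $B_t$ and $B'_t$, $0\le t<T$, be matrices with $\|B'_t-B_t\|\le\delta$. Suppose that
$\|B_{a,b}\|\le Ce^{\chi(b-a)}$ for all $0\le a\le b\le T$, where $\chi\ge0$ and
$TC\delta\le1$. Then
$$
\|B'_{0,T}-B_{0,T}\|\le2\,TC^2\delta\,e^{\chi T}.
$$
\end{lemma}

\begin{proof}
We write $B'_t=B_t+(B'_t-B_t)$ and expand the product. A term with $j$ differences contains
$j+1$ factors $B_{a,b}$, so its norm is at most $C^{j+1}\delta^je^{\chi T}$. The terms with
$j\ge1$ add up to at most $Ce^{\chi T}((1+C\delta)^T-1)$, and $e^u-1\le2u$ for $0\le u\le1$.
\end{proof}

We now fix the data for the proof. Let $K_0$ and $\gamma$ be given by Proposition
\ref{returns}. It suffices to prove the theorem with $3\e$ in place of $\e$, assuming that
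\begin{equation}\label{eps}
20\,q_0\,\e<\min\{\kappa,\theta\gamma\}.
\end{equation}
We take $n$ and $Z_1,Z_2,Z_3$ from the proposition and set
$$
f_i=G_n(Z_i),\qquad K=e^{\e n},\qquad r=e^{-\gamma n}.
$$
Below, ``for large $n$'' refers to a bound that depends only on the walk, $\e$, and
$q_0$. In particular, we assume that $K\ge K_0$.

Let $w$ be as in \eqref{word} and let $T=qn$. We concatenate the segments $0\le t\le n$ of
the trajectories
$$
Z_{i_1},\; Z^*_{i_2},\; Z_{i_3},\;\dots,\; Z^*_{i_q}.
$$
Each of them is $(n,\e)$-regular and continues the previous one. For $t=(j-1)n+a$ with
$0\le a<n$, let $p_t$, $h_t$, and $B_t$ be the point $x_a$, the diffeomorphism $g_a$, and
the matrix $A_a$ of the $j$-th segment. Let $p_T$ be the final point of the last segment. Then
\begin{equation}\label{pseudo}
w=h_{T-1}\cdots h_0,\qquad B_t=A(h_t,p_t),\qquad |h_tp_t-p_{t+1}|\le r .
\end{equation}
We denote by $A^{(j)}$ the product $A_{0,n}$ of the $j$-th segment.

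\subsection{The norm of $B_{0,T}$.}
An interval of times meets at most $q$ segments, so by \eqref{R1}
\begin{equation}\label{upper}
\|B_{a,b}\|\le K^qe^{\la(b-a)}\quad\text{for all }0\le a\le b\le T.
\end{equation}
We claim that for large $n$
\begin{equation}\label{lower}
\|B_{0,T}\|\ge\tfrac12K^{-2q}e^{\la T}.
\end{equation}
This is an elementary case of the avalanche principle \cite{GS}.
Let $\Pi_j$ be the projection onto $U^1_0$ along $V^1_0$ for the $j$-th segment. Suppose
that $u$ lies in the space $U^1_n$ of the $j$-th segment. Then $u$ is the projection of
$\Pi_{j+1}u$ onto this space along the space $V^1_0$ of the next segment, and hence
$|u|\le K|\Pi_{j+1}u|$. Together with \eqref{R3} this gives
$$
\|A^{(q)}\Pi_q\cdots A^{(1)}\Pi_1\|\ge K^{-2q}e^{\la T}.
$$
Also, $\|A^{(j)}\Pi_j\|\le K^2e^{\la n}$ and $\|A^{(j)}(\Id-\Pi_j)\|\le K^2e^{(\la-\kappa)n}$.
We write each $A^{(j)}$ as the sum of these two operators and expand $B_{0,T}$. The terms other
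than the one displayed above have total norm at most $2^qK^{2q}e^{\la T-\kappa n}$.
Since $4q\e<\kappa$, the estimate \eqref{lower} follows.

\subsection{Finding $z$ whose orbit follows the points $p_t$.}
We begin with the linear problem.

\begin{lemma}\label{linear}
For large $n$ there is a linear map that assigns to each sequence $(\xi_t)_{0\le t<T}$ in
$\R^d$ a sequence $(e_t)_{0\le t\le T}$ such that
$$
e_{t+1}=B_te_t+\xi_t\quad\text{and}\quad\max_t|e_t|\le K^{2q+5}\max_t|\xi_t|.
$$
\end{lemma}

\begin{proof}
All steps below are linear in $\xi$, and we assume that $\max|\xi_t|\le1$.
First we solve the equation on each segment separately. Using the time $0\le t\le n$
of the segment, we decompose $\xi_a=\xi_a^U+\xi_a^V\in U^0_{a+1}\oplus V^0_{a+1}$ and take
$$
e_t=\sum_{0\le a<t}A_{a+1,t}\,\xi^V_a\;-\sum_{t\le a<n}(A_{t,a+1}|_{U^0_t})^{-1}\xi^U_a .
$$
By \eqref{R2}, $|e_t|\le nK^2$. For $1\le j<q$, let $b_j$ be the final value of the solution on
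the $j$-th segment minus the initial value of the solution on the next one. Then
$|b_j|\le2nK^2$.

To remove these jumps, we consider vectors $\zeta_1,\dots,\zeta_{q-1}\in\R^d$. We write
$\zeta_j=v_j-u_j$, where $u_j$ is in the space $U^0_n$ of the $j$-th segment and $v_j$ is in
the space $V^0_0$ of the next one. Then $|u_j|,|v_j|\le K|\zeta_j|$. On the $j$-th segment
we add the solution of the homogeneous equation that lies in $U^0_t$ and ends at $u_j$, and
the one that starts at $v_{j-1}$, with the convention $v_0=u_q=0$. The new jumps are
$$
b_j-\zeta_j+A^{(j)}v_{j-1}-(A^{(j+1)}|_{U^0_0})^{-1}u_{j+1}
\;=:\;b_j-\zeta_j+(\mathcal N\zeta)_j+(\mathcal E\zeta)_j .
$$
In the maximum norm, \eqref{R2} gives $\|\mathcal N\|\le K^2$ and
$\|\mathcal E\|\le K^2e^{-\kappa n}$. The operator $\mathcal N$ is strictly triangular, so
$\|(\Id-\mathcal N)^{-1}\|\le qK^{2q}$. By \eqref{eps}, for large $n$ the operator
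$\Id-\mathcal N-\mathcal E$ has an inverse of norm at most $2qK^{2q}$. We take
$\zeta=(\Id-\mathcal N-\mathcal E)^{-1}b$. Then all jumps vanish, and the resulting solution is
bounded by
$$
nK^2+2K^2\cdot2qK^{2q}\cdot2nK^2\le9qnK^{2q+4}\le K^{2q+5}. \qedhere
$$
\end{proof}

Let $\rho=2K^{2q+5}r$. By \eqref{eps}, for large $n$ we have $\rho\le r_0$ and
$L\rho^{1+\theta}\le r$. For a sequence $e=(e_t)$ with $\max|e_t|\le\rho$ we set
$$
\xi_t(e)=\hat h_t(p_t+e_t)-p_{t+1}-B_te_t .
$$
By \eqref{holder} and \eqref{pseudo}, $|\xi_t(e)|\le2r$. Hence the composition of
$e\mapsto\xi(e)$ with the map from Lemma \ref{linear} is a continuous map of the ball
$\{\max|e_t|\le\rho\}$ to itself. By Brouwer's theorem it has a fixed point $e$, and then
$$
\hat h_t(p_t+e_t)=p_{t+1}+e_{t+1}\quad\text{for }\,0\le t<T.
$$
We set $z=z_0=\pr(p_0+e_0)$ and $z_t=p_t+e_t$ for $t\ge1$. Then $z_t\in M$,
$z_{t+1}=h_tz_t$, and $|z_t-p_t|\le2\rho$.

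Finally, we apply Lemma \ref{products} to $B_t$ and $B'_t=A(h_t,z_t)$ with $C=K^q$, $\chi=\la$, and
$\delta=L(2\rho)^\theta$. Its assumption on partial products is \eqref{upper}. Since
$(6q+5)\e<\theta\gamma$, we have $8TK^{4q}\delta\le1$ for large $n$. So the lemma applies and
gives $\|B'_{0,T}-B_{0,T}\|\le\frac14K^{-2q}e^{\la T}$. As $B'_{0,T}=A(w,z)$, the estimates
\eqref{upper} and \eqref{lower} yield
$$
\tfrac14K^{-2q}e^{\la T}\le\|D_zw\|\le2K^qe^{\la T}.
$$
Since $K^q=e^{\e T}$, we obtain $|\la-\frac1T\log\|D_zw\|\,|<3\e$ for large $n$. \qed


\section{Proofs of Theorem \ref{main} and Corollaries \ref{burnside} and \ref{law}}

\subsection{Proof of Corollary \ref{law}.}
Every free group of finite rank embeds in the free group of rank two. So we can assume
that the law is a nontrivial reduced word $W(a,b)$, of some length $N$. Suppose that $\la>0$.
We apply Theorem \ref{approx} with $q_0=2N$ and $\e=\la/2$, and substitute
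$a=f_1^{-1}f_2$ and $b=f_1^{-1}f_3$. The two expressions generate a free subgroup of rank
two in the free group on the symbols $f_1,f_2,f_3$. Hence, after cancellation, $W(a,b)$
is a word of the form \eqref{word} with $2\le q\le2N$. Its derivative has norm greater
than $1$ at some point, which contradicts $W(a,b)=\Id$. Thus $\la\le0$, and by \eqref{symm}
all exponents are zero. \qed

\vskip.1cm

From now on $\G$ is a subgroup of $\Diff^{1+\theta}(M)$ whose elements satisfy $g^N=\Id$.

\subsection{Counting elements with small derivatives.}
The next lemma is a simple quantitative $C^1$ form of Newman's theorem on periodic
transformations \cite{N}.

\begin{lemma}\label{newman}
There is $\eta=\eta(M,N)>0$ with the following property. Let $h$ be a $C^1$ diffeomorphism
of $M$ with $h^N=\Id$. Suppose that for some $x\in M$ and $0<\rho\le\eta$
$$
|hx-x|\le\eta\rho\quad\text{and}\quad\|A(h,z)-P_z\|\le\eta\;\text{ for all }z\in M
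\text{ with }|z-x|\le\rho .
$$
Then $h=\Id$.
\end{lemma}

\begin{proof}
We take $\eta\le1/(8N)$ so small that Riemannian balls of radius at most $\eta$ are convex
and that $\dist(z,z')\le2|z-z'|$ whenever $|z-z'|\le2\eta$. Let $B$ be the Riemannian ball of radius
$\rho$ around $x$. The map $u(z)=hz-z$ is $\eta$-Lipschitz on $B$ with respect to the Riemannian
distance, so $|u|\le2\eta\rho$ on $B$. If $\dist(z,x)<\rho/2$, it follows that the points
$h^jz$ with $0\le j\le N$ stay in $B$, and that
$$
|u(h^{j+1}z)-u(h^jz)|\le2\eta\,|u(h^jz)|\quad\text{for }0\le j<N.
$$
Therefore $|u(h^jz)-u(z)|\le((1+2\eta)^N-1)|u(z)|\le|u(z)|/2$. On the other hand,
$\sum_{j=0}^{N-1}u(h^jz)=h^Nz-z=0$, and so $u(z)=0$.

Thus the set of fixed points of $h$ has nonempty interior. At a limit point $x'$ of the
interior we have $hx'=x'$ and $A(h,x')=P_{x'}$. So the assumptions of the lemma hold at $x'$ with
a sufficiently small $\rho$, and $x'$ is an interior point. Since $M$ is connected, $h=\Id$.
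\end{proof}

Let $\Sigma$ be a finite symmetric subset of $\G$. For $x\in M$, $n\ge1$, and $K\ge1$ we denote by
$\mathcal G(x,n,K)$ the set of elements $G=g_{n-1}\cdots g_0$, $g_t\in\Sigma$, such that the points
$x_t=g_{t-1}\cdots g_0x$ satisfy
$$
\|\big(D_{x_a}(g_{b-1}\cdots g_a)\big)^{\pm1}\|\le K\quad\text{for all }0\le a<b\le n .
$$
The following pigeonhole argument is related to the use of subexponential growth of
derivatives in \cite{HKR}.

\begin{lemma}\label{count}
There is $C=C(M,N,\theta,\Sigma)$ such that $\#\,\mathcal G(x,n,K)\le(CnK)^C$ for all $x$, $n$, and $K$.
\end{lemma}

\begin{proof}
Let $\Lambda=(C_0nK)^{3/\theta}$, where $C_0$ is a large constant depending only on $M$, $N$,
$\theta$, and $\Sigma$. We claim that for $G\in\mathcal G(x,n,K)$ and $z\in M$ with $|z-x|\le1/\Lambda$
\begin{equation}\label{affine}
|Gz-Gx|\le\Lambda|z-x|\quad\text{and}\quad\|A(G,z)-A(G,x)\|\le\Lambda|z-x|^\theta .
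\end{equation}
Indeed, let $z_t$ be the orbit of $z$, let $e_t=z_t-x_t$, and let $A_t=A(g_t,x_t)$. Suppose that
$|e_a|\le2K|e_0|$ for all $a<t$. For large $C_0$ we have $2K|e_0|\le r_0$ and
$2nKL(2K|e_0|)^\theta\le1$, and so \eqref{holder} gives
$$
|e_t|\le|A_{0,t}e_0|+\sum_{a<t}\|A_{a+1,t}\|\,L|e_a|^{1+\theta}
\le K|e_0|+nKL(2K|e_0|)^{1+\theta}\le2K|e_0|.
$$
By induction this holds for all $t\le n$. Now Lemma \ref{products} with $\chi=0$ and
$\delta=L(2K|e_0|)^\theta$ yields $\|A(G,z)-A(G,x)\|\le4nLK^3|e_0|^\theta$, which proves the claim.
Since $G^{-1}\in\mathcal G(Gx,n,K)$, the same estimates hold for $G^{-1}$ near $Gx$.

Let $\rho=\Lambda^{-4/\theta}$. Suppose that $G,G'\in\mathcal G(x,n,K)$ satisfy
\begin{equation}\label{close}
|Gx-G'x|\le\rho^2\quad\text{and}\quad\|A(G,x)-A(G',x)\|\le\rho^2,
\end{equation}
and let $h=G^{-1}G'$. Then $|hx-x|\le\Lambda\rho^2\le\rho/\Lambda$. If $|z-x|\le\rho$, then
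$|G'z-Gx|\le2\Lambda\rho\le1/\Lambda$ and $\|A(G',z)\|\le\Lambda$. We compare
$$
A(h,z)=A(G^{-1},G'z)\,A(G',z)\quad\text{with}\quad P_x=A(G^{-1},Gx)\,A(G,x)
$$
using \eqref{affine} and \eqref{close}, and obtain
$$
\|A(h,z)-P_x\|\le\Lambda(2\Lambda\rho)^\theta\cdot\Lambda+K(\Lambda\rho^\theta+\rho^2)
\le3\Lambda^3\rho^\theta=3/\Lambda .
$$
The map $z\mapsto P_z$ is Lipschitz. So for large $C_0$ Lemma \ref{newman} applies and gives $G=G'$.

Thus the pairs $(Gx,A(G,x))$ for distinct $G\in\mathcal G(x,n,K)$ are $\rho^2$-separated. They lie in
the product of $M$ and the ball of radius $K$ in the space of $d\times d$ matrices. Hence their number
is bounded by a fixed power of $C_0nK$.
\end{proof}

\begin{proposition}\label{entropy}
Consider a reversible walk with values in $\G$, not necessarily ergodic. Then
$H(G_n\,|\,y_0)=o(n)$. Moreover, let $p^n_y\in\Prob(\G)$ be the law of $G_n^{-1}$ given $y_0=y$. Then
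\begin{equation}\label{reiter}
\liminf_{n\to\infty}\,\sum_{s\in S}\,\int_Y\big\|\,p^{n-1}_{\tau_sy}-c(s,y)\,p^n_y\,\big\|_1\,dm(y)=0 .
\end{equation}
\end{proposition}

\begin{proof}
Almost every ergodic component of $m$ for the group generated by the maps $\tau_s$ defines an ergodic
reversible walk. By Corollary \ref{law}, almost surely $\log\|(D_{x_0}G_n)^{\pm1}\|=o(n)$.
Let $\Sigma$ be the set of values of $c$ and their inverses. It follows that for each $\e>0$
the event $G_n\in\mathcal G(x_0,n,e^{\e n})$ has probability $1-o(1)$.
For a given $y_0$, the element $G_n$ takes at most $(\#S)^n$ values. So Lemma \ref{count} gives
$$
h_n:=H(G_n\,|\,y_0)\le\log2+C\log(Cne^{\e n})+o(1)\,n\log\#S .
$$
Since $\e$ is arbitrary, $h_n=o(n)$.

Given $y_0=y$ and $\om_0=s$, the law of $G_n^{-1}$ is $c(s,y)^{-1}p^{n-1}_{\tau_sy}$.
Since $\tau_s$ preserves $m$, we get $H(G_n\,|\,y_0,\om_0)=h_{n-1}$. By Pinsker's inequality,
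$$
\sum_{s\in S}\nu(s)\int_Y\big\|\,c(s,y)^{-1}p^{n-1}_{\tau_sy}-p^n_y\,\big\|_1^2\,dm
\le2I(\om_0;G_n\,|\,y_0)=2(h_n-h_{n-1}).
$$
The lower limit of the right side is zero, and \eqref{reiter} follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}
We fix $\e>0$ and a finite set $F\subset\G$ containing $e$. For a map $p:M\to\Prob(\G)$ we set
$$
\Delta_p(x)=\sum_{g\in F}\|\,p_{gx}-g\,p_x\|_1 .
$$
Let $\mathcal C$ be the convex set of continuous maps $p$ for which all $p_x$ are supported in a common
finite set. We first show that for every Borel probability measure $\mu$ on $M$
\begin{equation}\label{mean}
\inf_{p\in\mathcal C}\,\int_M\Delta_p\,d\mu=0 .
\end{equation}
Any $\mu$ is bounded above by twice a quasi-invariant probability measure, namely a convex
combination of its translates. So we can assume that $\mu$ is quasi-invariant.

We construct a reversible walk from the Maharam extension \cite{M}. Let $J_g$ be a positive Borel
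function such that $\mu(gE)=\int_EJ_g\,d\mu$ for all Borel sets $E$, with $J_e=1$. The map
$$
\tilde g(x,u)=(gx,\,u-\log J_g(x))
$$
is a bijection of $M\times\R$ preserving the measure $e^u\,du\,d\mu$. We fix a large $b>0$ and set
$$
Y_0=M\times[0,b],\qquad Y_g=Y_0\cap\tilde g^{-1}Y_0,\qquad Y=Y_0\times\{0,1\}.
$$
Let $m$ be the normalized sum of the measures $e^u\,du\,d\mu$ on the two copies of $Y_0$,
and let $\pi$ be the projection to $M$. We take $S=F$ with the trivial involution and the
uniform vector $\nu$. For $g\in F$, we let $\tau_g$ interchange the points $(y,0)$ and
$(\tilde gy,1)$ for all $y\in Y_g$, and we set
$$
c(g,(y,0))=g\quad\text{and}\quad c(g,(\tilde gy,1))=g^{-1}.
$$
At all other points we let $\tau_g$ be the identity and $c(g,\cdot)=e$. This is a reversible walk.

We write $q^n_y=p^n_{(y,0)}$ for $y\in Y_0$. For $y\in Y_g$,
$$
\|\,q^n_{\tilde gy}-g\,q^n_y\|_1\le\big\|\,p^n_{(\tilde gy,0)}-p^{n-1}_{(\tilde gy,1)}\big\|_1
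+\big\|\,p^{n-1}_{(\tilde gy,1)}-g\,p^n_{(y,0)}\big\|_1 .
$$
The two terms on the right are the integrands in \eqref{reiter} for $s=e$ and $s=g$. Since
$\tilde g$ preserves $e^u\,du\,d\mu$ and $e^u\ge1$ on $Y_0$, we obtain
\begin{equation}\label{reiter2}
\liminf_{n\to\infty}\,\sum_{g\in F}\,\int_{Y_g}\|\,q^n_{\tilde gy}-g\,q^n_y\|_1\,du\,d\mu=0 .
\end{equation}
Now we take $p_x=\frac1b\int_0^bq^n_{(x,u)}\,du$. The map $\tilde g$ acts on the coordinate $u$ by a
translation, and hence
$$
\int_M\|\,p_{gx}-g\,p_x\|_1\,d\mu\le\frac1b\int_{Y_g}\|\,q^n_{\tilde gy}-g\,q^n_y\|_1\,du\,d\mu
+2\int_M\min\Big\{1,\frac{|\log J_g|}b\Big\}\,d\mu .
$$
Choosing first $b$, and then $n$ by \eqref{reiter2}, we make $\int\Delta_p\,d\mu$ arbitrarily small.
The map $p$ is measurable and takes values in a finite dimensional simplex. So it can be approximated by
elements of $\mathcal C$ in $L^1(\sum_{g\in F}g_*\mu)$, and \eqref{mean} follows.

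We pass from \eqref{mean} to a uniform bound by the standard separation argument, cf.\ \cite{AR}.
Since $\Delta_p$ is convex in $p$, the set
$$
\mathcal D=\{\varphi\in C(M):\ \varphi\ge\Delta_p\text{ for some }p\in\mathcal C\}
$$
is convex. Suppose that it is disjoint from the open convex set $\{\varphi:\max\varphi<\e\}$. Then
the two sets are separated by a nonzero functional. This functional is positive, since it is bounded
above on the second set. So there is a probability measure $\mu$ with $\int\varphi\,d\mu\ge\e$ for
all $\varphi\in\mathcal D$, which contradicts \eqref{mean}. Thus $\max\Delta_p<\e$ for some $p\in\mathcal C$,
and the action is topologically amenable.

Suppose now that $\G$ preserves a probability measure $\mu$. For $p$ as in Definition \ref{amenable},
the measure $\bar p=\int p_x\,d\mu$ satisfies $\|\bar p-g\bar p\|_1<\e$ for all $g\in F$. This is
Reiter's condition, so $\G$ is amenable. For the basic example of a reversible walk, $G_n$ is
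independent of $y_0$ and has law $\nu^{*n}$. Hence $H(\nu^{*n})=o(n)$ by Proposition \ref{entropy}. \qed

\subsection{Proof of Corollary \ref{burnside}.}
By a theorem of Adian \cite{Ad}, the group $B(k,N)$ is not amenable for $k\ge2$ and odd $N\ge665$.
So (i) follows from Theorem \ref{main}. A discrete group with property (T) is finitely generated, and
all its amenable quotients are finite \cite{BHV}. Applying Theorem \ref{main} to the image of the group
in $\Diff^{1+\theta}(M)$, we obtain (ii). \qed


\end{document}
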